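\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,parskip,enumitem}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}{Definition}[section]
\newtheorem{example}{Example}[section]
\newtheorem*{remark}{Remark}
\DeclareMathOperator{\wt}{wt}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}

\title{Strip moves and phase separation in the ABC model on a ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
The ABC model is an exclusion process in which three species of particles on a ring exchange places with a cyclic bias $q$. Evans, Kafri, Koduvely and Mukamel predicted in 1998 that it separates into three pure domains at all positive densities. They verified this for equal densities, where the model is reversible. We prove the prediction for every $q\in(0,1)$ and all positive densities. Up to an exponentially small error in total variation, the stationary state is a uniformly rotated state with three domains, whose walls carry independent $q$-weighted Young diagrams. The proof cuts the ring into segments with explicit weights, and compares states by removing and reinserting strips of rhombi.
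\end{abstract}

\section{Introduction}

In one dimension, short-range interactions at positive temperature cannot sort a mixture into macroscopic domains. Local dynamics can behave differently, and the standard example is the \emph{ABC model} of Evans, Kafri, Koduvely and Mukamel \cite{EKKMa,EKKMb}. In this paper we determine its stationary state, up to an exponentially small error, at arbitrary positive densities.

A state of the model is a word in the letters $A,B,C$ written on a ring of $N$ sites. Adjacent letters swap according to
\[
AB\ \underset{1}{\overset{q}{\rightleftarrows}}\ BA,\qquad
BC\ \underset{1}{\overset{q}{\rightleftarrows}}\ CB,\qquad
CA\ \underset{1}{\overset{q}{\rightleftarrows}}\ AC,
\]
where $0<q<1$. The numbers $N_A,N_B,N_C$ of letters of each type are conserved. The prediction of \cite{EKKMa,EKKMb} is that if all three are of order $N$, then a typical stationary state looks like a rotation of $A^{N_A}B^{N_B}C^{N_C}$, and the currents are exponentially small.

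When $N_A=N_B=N_C$, the model satisfies detailed balance, and the prediction was confirmed in those papers from the explicit stationary weights. For unequal densities detailed balance fails and no formula for the weights is known; see the review \cite{BE}. There the prediction rested on simulations and on a heuristic description of coarsening. Such evidence needs care: in a related model, an exact solution showed that a condensation seen in simulations is a finite-size effect \cite{RSS}. Later work on the ABC model has largely concerned the weakly asymmetric scaling $q=e^{-\beta/N}$ \cite{CDE,BDLW,BCP}, and the model on an interval, which is reversible at all densities \cite{ACLMMS}. Closest to our setting is the work of Misturini \cite{Mis} on the limit $q\to0$. To our knowledge, phase separation has not been proved for any fixed $q\in(0,1)$ and unequal limiting densities.

We take the idea of cutting the ring from Mandelshtam's study of another three-letter process on a ring, the inhomogeneous two-species TASEP \cite{Man}. There a state is drawn as a lattice path, and a swap as a rhombus. The ring is cut at marker particles, so that the weight of a state factors over segments encoded by Young diagrams, and states are related by removing and reinserting an entire strip of rhombi. In \cite{Man} these operations give exact identities. We use similar ones to get inequalities. Our markers are temporary, and the factorization holds only until one of them is disturbed. Our strips serve as paths in the state space, which carry particles from one domain to another and dissolve small clusters.

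The plan of the paper is as follows. In Section \ref{sec_model} we introduce strips and diagrams and state the main result, Theorem \ref{main}. In Section \ref{sec_coarsen} we show that from any state, three pure domains form in expected time $\exp(O(N\log^4N))$. In Section \ref{sec_cut} we show that, once they have formed, a long excursion has probability at most $\exp(-cN^{1.01})$. Section \ref{sec_stat} combines the two estimates. Comparing the cost of leaving a state with the cost of returning to it is the method of Freidlin and Wentzell \cite{FW}. The difficulty here is that $q$ is fixed, so entropy cannot be ignored.

\section{The ABC model and Young diagrams}\label{sec_model}

Fix $q\in(0,1)$ and $\rho>0$. Throughout, $N$ is large and
\[
m:=\min(N_A,N_B,N_C)\geq\rho N .
\]
The constant $c>0$ may change from line to line. It depends only on $q$ and $\rho$, as do all constants implied by $O(\cdot)$. The chain $(X_t)$ is irreducible, and we write $\pi$ for its stationary distribution.

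The rates are invariant under the cyclic permutation of the letters, and under reversing the word while exchanging two letters. We use these symmetries freely.

\subsection{Tiles and strips}

Draw a word as a path on the triangular lattice, giving the three letters three directions at mutual angles $120^\circ$. A swap pushes the path across a rhombus. The following statistic counts these rhombi with signs.

\begin{defn}
The pairs $AB,BC,CA$ are \emph{ordered}, and $BA,CB,AC$ are \emph{reversed}. For a word $X$ on a segment, the \emph{energy} $E(X)$ is the number of pairs $i<j$ such that $X_iX_j$ is reversed. The \emph{weight} of $X$ is $\wt(X)=q^{E(X)}$.
\end{defn}

\begin{defn}
A \emph{strip move} deletes a letter and reinserts it elsewhere. We carry it out by swapping the letter successively with the letters of other types that it passes. Passing a letter of its own type needs no swap.
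\end{defn}

\begin{example}\label{ex_pair}
Moving an $A$ to the right raises the energy by one for each $B$ passed, and lowers it by one for each $C$ passed. The words $BCA$, $BAC$, $ABC$ have energies $1,2,1$, so the block $BC$ can pass an $A$ at no net cost.
\end{example}

A swap of rate $q$ raises $E$ by one, and a swap of rate $1$ lowers it by one. Hence on a segment with closed ends the chain is reversible with respect to $\wt$, and its transition probabilities satisfy
\begin{equation}\label{rev}
P_t(X,Y)\leq \wt(Y)/\wt(X).
\end{equation}
Its Dirichlet form and norm are
\[
\D(f)=\sum_e\wt(e)(\nabla_ef)^2,\qquad \|f\|^2=\sum_X\wt(X)f(X)^2 .
\]
Here $e$ runs over unordered pairs of words that differ by a swap, $\wt(e)$ is the smaller of their weights, and $\nabla_ef$ is the difference of the values of $f$. If $\gamma\|f\|^2\leq\D(f)$ for all $f$ vanishing outside a set $\cS$, then by the spectral theorem
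\begin{equation}\label{exit}
\PP_X(\text{the chain stays in $\cS$ up to time $t$})\leq\big(\wt(\cS)/\wt(X)\big)^{1/2}e^{-\gamma t}.
\end{equation}
We will prove such inequalities by the method of paths \cite{DS}.

On the ring, each possible swap has rate at least $q$, and the total rate is at most $N$. So any prescribed sequence of $n$ swaps occurs, as the next $n$ jumps and within time $n$, with probability at least $(c/N)^n$. We call this \emph{forcing} the sequence.

\subsection{The chain on Young diagrams}

A word in the two letters $A,B$ determines a Young diagram $\lambda$. Each $A$ gives a row, whose length is the number of $B$'s to its left. Thus $|\lambda|$ is the energy of the word. Let $r(\lambda)$ be the length of the longest row and $h(\lambda)$ the number of nonempty rows. The same encoding applies to $B,C$ and to $C,A$.

The \emph{diagram chain} $(\lambda_t)$ adds each addable box at rate $q$ and removes each removable box at rate $1$. It is the asymmetric exclusion process on $\mathbb{Z}$ for the infinite word $\cdots AAABBB\cdots$, with the $A$'s as particles. Its reversible distribution is
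\[
\nu(\lambda)=q^{|\lambda|}/Z,\qquad Z=\prod_{i\geq1}(1-q^i)^{-1},
\]
and \eqref{rev} holds for it. There are $e^{O(\sqrt u)}$ diagrams with at most $u$ boxes, so
\begin{equation}\label{tail}
\sum_{|\lambda|>u}q^{|\lambda|}=O(q^{2u/3}).
\end{equation}

\begin{lemma}\label{diagram}
The following hold, and (i) and (ii) also hold with $h$ in place of $r$.
\begin{enumerate}[label=(\roman*)]
\item $\sum_{r(\lambda)=u}q^{|\lambda|}\leq Zq^u$.
\item For $u\geq1$, $\ \PP\big(\max_{s\leq t}r(\lambda_s)\geq r(\lambda_0)+u\big)\leq Ztq^u$.
\item The diagram chain has a positive spectral gap. In particular, the law of $\lambda_t$ is within $O(q^{-|\lambda_0|/2}e^{-ct})$ of $\nu$ in total variation.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), delete the first row.

For (ii), suppose first that $\lambda_0=\emptyset$. By \eqref{rev} and (i), the expected number of jumps of $r$ from $u-1$ to $u$ by time $t$ is at most $Ztq^u$. In general, $r$ is the position of the rightmost particle, up to a constant. Fill all sites to the left of that particle. Running both configurations with the same clocks preserves inclusion, and this reduces the claim to the first case.

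For (iii), let $\lambda^{(j)}$ be obtained from $\lambda$ by removing $j$ boxes, always from the last nonempty row. By Cauchy--Schwarz,
\[
q^{|\lambda|}\big(f(\lambda)-f(\emptyset)\big)^2\leq O(1)\sum_{j<|\lambda|}q^{j/2}\,q^{|\lambda^{(j)}|}\big(f(\lambda^{(j)})-f(\lambda^{(j+1)})\big)^2 .
\]
Given $j$ and $\lambda^{(j)}$, there are $e^{O(\sqrt j)}$ choices of $\lambda$. Summing over $\lambda$ gives $\|f-f(\emptyset)\|^2=O(\D(f))$.
\end{proof}

\subsection{Frames and the main theorem}

\begin{defn}
A \emph{frame} is a state with no reversed pair of adjacent letters. It consists of $3w$ maximal constant blocks for some $w\geq1$, called \emph{domains}, whose types run cyclically through $A,B,C$. We write $\ell_j$ for the length of domain $j$, with $j\in\mathbb{Z}/3w\mathbb{Z}$. A frame with $w=1$ is a \emph{ground state}. The set of the $N$ ground states is $\G$, and its hitting time is $\tau_\G$.
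\end{defn}

\begin{defn}
Attach a Young diagram $\lambda^j$ to the wall between domains $j$ and $j+1$ of a frame, for every $j$. The \emph{clearance} of domain $j$ is
\[
\ell_j-r(\lambda^{j-1})-h(\lambda^j).
\]
If all clearances are nonnegative, performing at each wall the swaps recorded by its diagram gives a state, which we call a \emph{state of the frame}.
\end{defn}

The clearance counts the letters of a domain that have been passed by no letter of either neighbor. Conversely, suppose a cyclic word consists of constant blocks of length at least $k$, with types running through $A,B,C$, and that consecutive blocks are separated by words in their two letters. Then it is a state of a frame with all clearances at least $k$.

While all clearances are positive, the possible swaps are exactly the additions and removals of boxes. Hence the ABC model evolves as $3w$ independent diagram chains until the first time $\sigma$ at which a clearance vanishes.

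\begin{lemma}\label{collision}
If every domain has length at least $b>2k$, and every diagram initially has at most $k$ boxes, then $\PP(\sigma\leq t)=O(N^2tq^{b-2k})$.
\end{lemma}

\begin{proof}
By \eqref{rev} and Lemma \ref{diagram}(i), at any fixed time the independent diagram chains give domain $j$ clearance $1$ with probability at most $\ell_jZ^2q^{\ell_j-1-2k}$. The clearance decreases at rate $2q$. Integrate over time and sum over $j$.
\end{proof}

\begin{defn}
Choose a ground state uniformly at random. Attach to its walls three independent diagrams with law $\nu$, conditioned on all clearances being positive. Let $\nu_N$ be the law of the resulting state.
\end{defn}

By Lemma \ref{diagram}(i), the conditioning event has probability $1-O(Nq^m)$. We can now state the main result.

\begin{thm}\label{main}
Let $q\in(0,1)$ and $\rho>0$. If $m=\min(N_A,N_B,N_C)\geq\rho N$, then
\[
\|\pi-\nu_N\|_{\mathrm{TV}}\leq q^{m}\,e^{O(N^{3/5})}.
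\]
\end{thm}

\begin{cor}\label{cor}
Under the same assumptions:
\begin{enumerate}[label=(\roman*)]
\item the stationary probability of being more than $u$ swaps away from every ground state is $O(q^{u/2}+q^{m/2})$;
\item the stationary current of each species is at most $q^me^{O(N^{3/5})}$ in absolute value.
\end{enumerate}
\end{cor}

\begin{example}
The theorem gives $\pi(\G)\to Z^{-3}$, whatever the densities are. For $q=1/2$, the ring is perfectly sorted for about $2.4\%$ of the time when $N$ is large.
\end{example}

\section{Coarsening by strip moves}\label{sec_coarsen}

In this section we prove the following estimate.

\begin{prop}\label{global}
For every state $X$, we have $\EE_X\tau_\G\leq\exp\big(O(N\log^4N)\big)$.
\end{prop}

We describe one route to $\G$ and bound its probability from below. The route follows the heuristic of \cite{EKKMb} that particles cross the shortest domain first. Set
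\[
k=\lceil\log^2N\rceil,\qquad L=100k,
\]
so that $q^k$ is smaller than any power of $1/N$. A state of a frame is \emph{calm} if each diagram has at most $k$ boxes. In this section we identify frames that differ by a rotation.

\subsection{Three steps}

\begin{lemma}\label{settle}
Start from a state of a frame with all clearances at least $k$. With probability at least $1/2$, the state at time $N^3$ is a calm state of the same frame.
\end{lemma}

\begin{proof}
There are at most $N$ walls, and each diagram has at most $N^2$ boxes. By Lemma \ref{diagram}(ii) with $u=\lfloor k/2\rfloor$, we have $\sigma>N^3$ with probability $1-o(1)$. By Lemma \ref{diagram}(iii) and \eqref{tail}, all the independent diagram chains have at most $k$ boxes at time $N^3$ with probability $1-o(1)$.
\end{proof}

\begin{lemma}\label{prepare}
From any state, $O(LN)$ swaps lead to a state of a frame with all clearances at least $L$.
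\end{lemma}

\begin{proof}
Cut the ring anywhere, and move $2L$ letters of each type to the end of the word. Read the rest from the left, closing a segment as soon as it contains $2L$ letters of each type. What is left over forms a last segment together with the $6L$ moved letters. Every segment now has at least $2L$ letters of each type, and fewer than $4L$ letters of some type.

According to whether that type is $A$, $B$ or $C$, use $O(L)$ strip moves inside the segment to bring it to the form
\[
A^{n}B^L\,u\,C^L,\qquad A^LB^{n}C^L\,u\,A^LB^LC^L,\qquad\text{or}\qquad A^L\,u\,B^LC^{n}.
\]
Here $n\geq L$, and $u$ is a word in the other two letters. The concatenation of these segments has the required form.
\end{proof}

\begin{defn}
In a frame with $w\geq2$, a \emph{transfer across domain $j$} is the strip move that takes one letter from domain $j-1$ to domain $j+2$, or from domain $j+1$ to domain $j-2$.
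\end{defn}

\begin{lemma}\label{transfer}
Start from a calm state of a frame in which $w\geq2$ and all domains have length at least $L$. Fix a transfer across a shortest domain. With probability at least $\exp(-O(k\log N))$, the chain reaches a calm state of the new frame within time $e^{O(N)}$.
\end{lemma}

\begin{proof}
By symmetry, let the shortest domain be domain $j$, of type $B$ and length $b$, and let the transferred letter be an $A$ from domain $j-1$. First force $\lambda^{j-1}$ to become empty, which takes at most $k$ swaps.

Now run the independent diagram chains. Let $\theta$ be the first time at which $\lambda^{j-1}$ is a single row of length $b-20k$, and put $t=q^{-(b-10k)}$. The mean of $\theta$ is at most the total weight times the effective resistance \cite[Chapter 2]{LP}. Bounding the resistance by that of the path which lengthens the row one box at a time, we get
\[
\EE\theta\leq Z\sum_{i\leq b-20k}q^{-i}=O(tq^{10k}).
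\]
Since no domain is shorter than $b$, Lemma \ref{collision} gives $\PP(\sigma\leq t)=O(N^2q^{8k})$. The other diagrams are independent of $\theta$. By \eqref{rev} and \eqref{tail}, one of them has more than $3k$ boxes at time $\theta$ with probability $O(Nq^k)$. So with probability $1-o(1)$ we have $\theta\leq t<\sigma$, and all other diagrams have at most $3k$ boxes at time $\theta$.

On this event, force $\lambda^j$ to become empty. Then force the displaced $A$ past the remaining $20k$ letters $B$ and the next $k$ letters $C$. This takes at most $24k$ swaps. The result is a state of the new frame in which domain $j+1$ has clearance $k$, and all other clearances are at least $L-1-6k$. Lemma \ref{settle} completes the proof.
\end{proof}

\subsection{Reducing the number of domains}

Suppose $w\geq2$, the state is calm, and all domains have length at least $L$. A \emph{stage} is the following procedure. Choose a shortest domain and the shorter of its two neighbors. We call them the \emph{pair}, and call the length of that neighbor the \emph{size} of the stage.

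As long as one member of the pair is longer than $L$, transfer a letter from the longer member across the shorter one, breaking ties arbitrarily. The receiving domain is not in the pair, because $3w\geq6$. Thus only the members of the pair shrink, and the shorter member is always a shortest domain. So Lemma \ref{transfer} applies at every step. The number of transfers is at most twice the size of the stage.

Both members now have length $L$. By symmetry, say they have types $A$ and $B$. Force the three diagrams touching them to become empty. Then, using the first $k$ letters of the next domain, force the rearrangement
\[
A^LB^LC^k\longrightarrow B^LC^kA^L .
\]
This takes $O(k^2)$ swaps. The result is a state of a frame with $3(w-1)$ domains and all clearances at least $k$, and we apply Lemma \ref{settle} to make it calm.

Over the whole stage, six consecutive domains with the pair in the middle have merged into three:
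\begin{equation}\label{merge}
B^{b_0}C^{c_0}A^{a_1}B^{b_1}C^{c_1}A^{a_2}\longrightarrow B^{b_0+b_1}C^{c_0+c_1}A^{a_1+a_2}.
\end{equation}

\begin{lemma}\label{amortize}
Perform stages until $w=1$. The sum of their sizes is $O(N\log N)$.
\end{lemma}

\begin{proof}
Fix an integer $x\geq1$. Call a domain \emph{large} if its length is at least $x$, and \emph{small} otherwise. Define
\[
\Psi=\#\{\text{large domains}\}+\#\{\text{large domains followed by a small one}\}+\frac2x\sum_{\text{small }j}\ell_j .
\]
Then $0\leq\Psi\leq2N/x$. Consider the following operations on a cyclic list of lengths.
\begin{itemize}
\item Deleting a small domain and adding its letters to any other domain does not increase $\Psi$. Indeed, if the receiving domain becomes large, the first two terms gain at most $2$ together, and the third loses at least $2$. If both neighbors of the deleted domain are large, then $\Psi$ decreases by at least $1$.
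\item Merging two adjacent large domains decreases $\Psi$ by $1$.
\item Exchanging two adjacent large domains leaves $\Psi$ unchanged.
\end{itemize}
In particular, merging two adjacent domains never increases $\Psi$. There are three cases for a stage.

\emph{Case 1: the size is less than $x$.} Both members of the pair are small. The stage \eqref{merge} deletes them, reassigns their letters, and merges two adjacent domains. So $\Psi$ does not increase.

\emph{Case 2: the size is at least $x$ and the shortest domain is small.} Both of its neighbors are large. The stage deletes it, reassigns its letters, exchanges the two neighbors, and merges each of them with an adjacent domain. So $\Psi$ decreases by at least $1$.

\emph{Case 3: all domains are large.} Then $\Psi$ decreases by $3$.

Hence at most $2N/x$ stages have size at least $x$. Sum over $1\leq x\leq N$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{global}]
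Force the swaps of Lemma \ref{prepare}, apply Lemma \ref{settle}, perform stages until $w=1$, and force the last three diagrams to become empty. There are at most $N/L$ stages, and $O(N\log N)$ transfers by Lemma \ref{amortize}. Outside the transfers we force $O(kN)$ swaps. By the strong Markov property, the route is followed with probability at least
\[
\exp\big(-O(kN\log^2N)\big)=\exp\big(-O(N\log^4N)\big),
\]
and it takes time $e^{O(N)}$. The bound is uniform in the starting state, so we may repeat the attempt until it succeeds.
\end{proof}

\section{Cutting the ring at markers}\label{sec_cut}

Proposition \ref{global} allows an excursion from $\G$ to last much longer than $e^{O(N)}$. We now show that such excursions are rare enough to be ignored. We use the parameters
\[
K=N^{0.01},\qquad H=NK,\qquad \delta=\lfloor N^{0.9}\rfloor,\qquad\Lambda=K^2\delta,\qquad T=\exp(N^{3/5}).
\]

\subsection{A potential on the ring}

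Energy is not defined on the ring: carrying an $A$ once around changes it by $N_B-N_C$. We repair this by rescaling the energy differently in the three domains.

View the ring as the circle $\mathbb{R}/N\mathbb{Z}$, with the sites at half-integers. A ground state $g$ divides the circle into intervals $D_A,D_B,D_C$. Put $s_0=\rho/14$. Define a function $s$ on the circle by adding to the constant $s_0$ a symmetric tent function on the middle third of each interval. The heights of the tents are chosen so that $s$ has integral $s_0N$ over each of $D_A,D_B,D_C$. Then $s_0\leq s\leq1/2$, and $s$ has Lipschitz constant $O(1/N)$.

Let $v_A$ be the continuous function that vanishes on $D_A$, has derivative $s$ on $D_B$, and has derivative $-s$ on $D_C$. It exists because the integrals of $s$ agree. Define $v_B$ and $v_C$ by cyclic symmetry.

\begin{defn}
For a state $X$, with letter $X_y$ at site $y$, let
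\[
V_g(X)=\sum_yv_{X_y}(y),\qquad V(X)=\min_{g\in\G}V_g(X).
\]
For an arc $I$ of the ring, $V_I$ is the part of the sum $V_g$ coming from the sites of $I$. A letter $X_y$ is \emph{misplaced} if $X_y\neq g_y$.
\end{defn}

A swap changes $V_g$ by at most $1$. Each letter contributes at least $s_0$ times its distance from its own interval, which gives the following at once.

\begin{lemma}\label{few}
A word on an arc $I$ with $V_I\leq3H$ has $O(\sqrt H)$ misplaced letters. Only $O(K)$ of its letters are at distance $m/4$ or more from their own interval. The number of such words is $\exp(O(\sqrt H\log N))$, which is less than $T$. The same holds for states on the ring with $V_g\leq3H$.
\end{lemma}

\begin{prop}\label{local}
If $V(X)\leq H/2$, then $\PP_X(\tau_\G>NT)\leq q^{H/3}$.
\end{prop}

We prove this in the remainder of the section.

\subsection{Markers and arcs}

Let $X\notin\G$ satisfy $V(X)\leq H$, and fix $g$ with $V_g(X)=V(X)$. Divide the middle half of each of $D_A,D_B,D_C$ into intervals of length between $\Lambda$ and $2\Lambda$. By Lemma \ref{few}, each of these intervals contains $2\delta$ consecutive sites with no misplaced letter. In each interval choose one such stretch, and call its middle bond a \emph{marker}.

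The markers cut the ring into $O(N^{0.08})$ \emph{arcs}. Three of them are \emph{corner arcs}, each containing a wall of $g$, and on these $s=s_0$. The others are \emph{middle arcs}, of length at most $4\Lambda$.

A \emph{contact} occurs when a misplaced letter reaches a site adjacent to a marker. Before the first contact, the two letters at each marker are equal, so no swap takes place there. Up to that time the arcs therefore evolve as independent reversible chains with closed ends. We let these chains run forever, each with its own clocks, and write $Y^I_t$ for the word on $I$.

For each arc $I$, fix a value $s_I$ taken by $s$ on $I$, and let $\Delta_I(t)=E(Y^I_t)-E(Y^I_0)$.

\begin{lemma}\label{compare}
If $V_I(Y^I_t)\leq3H$ for every arc $I$, then
\[
\sum_I\big(V_I(Y^I_t)-V_I(Y^I_0)\big)=\sum_Is_I\Delta_I(t)+O(N^{0.85}).
\]
\end{lemma}

\begin{proof}
For a word on $I$, write $[BA]$ for the number of pairs consisting of a $B$ to the left of an $A$, and similarly for other pairs. Write $\sum_A$ for a sum over the sites $y$ that carry an $A$. The symbol $\equiv$ denotes equality up to a constant depending only on the arc and its numbers of letters. Thus
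\[
\textstyle\sum_Ay\equiv[BA]+[CA],\qquad-\sum_Cy\equiv[CB]+[CA],\qquad[CA]\equiv-[AC].
\]

\emph{Case 1: a middle arc in $D_B$, with $n$ misplaced letters.} Since $s=s_I+O(\Lambda/N)$ on $I$,
\[
\textstyle V_I\equiv s_I\big(\sum_Ay-\sum_Cy\big)+O(n\Lambda^2/N)\equiv s_I\big(E-3[AC]\big)+O(n\Lambda^2/N).
\]
Here $[AC]\leq n^2$. The numbers $n$ add up to $O(K)$, so the total error from middle arcs is $O(K^2+K\Lambda^2/N)=O(N^{0.85})$.

\emph{Case 2: the corner arc between $D_A$ and $D_B$.} Put the wall at $y=0$, and let $y_\pm=\max(\pm y,0)$. On $I$ we have $v_A=s_0y_+$, $v_B=s_0y_-$ and $v_C=s_0(N-|y|)$. Hence
\[
\textstyle V_I/s_0\equiv\sum_Ay-\sum_C(y_-+|y|).
\]
Subtracting $E=[BA]+[CB]+[AC]$ gives
\[
\textstyle V_I/s_0-E\equiv\sum_C\big(2a(y)-b(y)-y_--|y|\big),
\]
where $a(y)$ and $b(y)$ count the $A$'s and $B$'s of the arc to the right of $y$. By Lemma \ref{few}, $a(y)=y_-+O(\sqrt H)$ and $b(y)\equiv-y_++O(\sqrt H)$. So each summand is a constant plus $O(\sqrt H)$. The arc contains $O(K)$ letters $C$, so the error is $O(K\sqrt H)$.

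The other arcs are handled by symmetry.
\end{proof}

Let $\cS_I$ be the set of rearrangements of $Y_0^I$ that have $V_I\leq2H$ and no misplaced letter at either end site. Let $\tau_I$ be the exit time of $Y^I$ from $\cS_I$.

\begin{lemma}\label{sup}
Let $M_I=\sup_{t\leq\tau_I\wedge T}q^{-s_I\Delta_I(t)}$. Then $\EE M_I\leq e^{O(N^{3/5})}$.
\end{lemma}

\begin{proof}
By \eqref{rev} and reversibility, the expected number of visits to a word $Y$ by time $T$ is at most $(1+NT)\wt(Y)/\wt(Y^I_0)$. Since $M_I\geq1$ and $s_I\leq1$, the variable $M_I$ is at most the sum of $\wt(Y^I_0)/\wt(Y)$ over the words $Y$ visited by time $\tau_I\wedge T$. All of these have $V_I\leq3H$, and Lemma \ref{few} bounds their number.
\end{proof}

\subsection{The cost of a contact}

A lone misplaced letter can travel far only by gaining or losing a large amount of energy. A cluster, such as $C^nA^n$ in a background of $B$'s, can travel at constant energy. The next lemma shows that this is unlikely. The reason is that whenever a $B$ is passing through such a cluster, the strip move of Example \ref{ex_pair} lets a $C$ escape at no cost.

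\begin{lemma}\label{contact}
Let $\mathcal{C}_I$ be the event that $\tau_I\leq T$ and that a contact occurs in $I$ at time $\tau_I$. Then
\[
\EE\big[q^{-\Delta_I(\tau_I)/2};\,\mathcal{C}_I\big]\leq e^{-c\delta/K}.
\]
\end{lemma}

\begin{proof}
By symmetry it suffices to treat a contact at the right end of $I$, when this end lies in $D_B$. For a word on $I$, let $n_A$ and $n_C$ be the numbers of $B$'s to the right of the last $A$ and of the last $C$. We take the value $\infty$ if there is no such letter. Put $d=\lfloor\delta/4\rfloor$ and
\[
\phi=\min(2d,\ n_C,\ n_A+d).
\]
The initial word has $\phi=2d$. A word one swap away from a contact at the right end has $\phi\leq d+1$.

A swap changes $\phi$ by at most $1$, and at most four swaps of a given word change it. Call $Y\in\cS_I$ \emph{active} if some swap of $Y$ changes $\phi$. We claim that for $f$ vanishing outside $\cS_I$,
\begin{equation}\label{hardy}
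\sum_{Y\text{ active}}\wt(Y)f(Y)^2\leq O(K^2)\,\D(f)+O(Nq^d)\,\|f\|^2 .
\end{equation}
An active word falls under one of two cases.

\emph{Case 1: the last $C$ is adjacent to a $B$, and $n_C\leq2d$.} The last $\delta$ sites of $I$ contain $O(K)$ misplaced letters. Hence the last $C$ lies among these sites, and there are $O(K)$ letters $A$ to its right.

Using at most one swap $CB\to BC$, make the last $C$ part of a block $BC$. Then move this block to the right end of the arc. It passes a $B$ by the swap $BCB\to BBC$, which lowers the energy by one. It passes an $A$ by the two swaps of Example \ref{ex_pair}. This path ends at a contact, where $f=0$.

If the block has passed $j(e)$ letters $B$ before the edge $e$ of the path, then $\wt(Y)\leq q^{j(e)-1}\wt(e)$. Also $\sum_eq^{j(e)/2}=O(K)$. By Cauchy--Schwarz,
\[
\wt(Y)f(Y)^2\leq O(K)\sum_eq^{j(e)/2}\wt(e)(\nabla_ef)^2 .
\]
Given $e$ and $j(e)$, the word $Y$ is determined, up to $O(1)$ choices, by the number of $A$'s that the block has passed. So there are $O(K)$ possibilities for $Y$. Summing over $Y$ gives $O(K^2)\D(f)$.

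\emph{Case 2: $n_A+d\leq\min(n_C,2d)$.} There are at least $d$ letters $B$ to the left of the last $A$ and to the right of every $C$. Move the last $A$ to the left past $d$ of them. This is a path $e_1,\dots,e_d$ on which each swap lowers the energy. If it ends at $Y'$, then
\[
\wt(Y)f(Y)^2\leq O(1)\sum_{j=1}^dq^{j/2}\wt(e_j)(\nabla_{e_j}f)^2+2q^d\wt(Y')f(Y')^2 .
\]
The pair $(j,e_j)$ determines $Y$, and each $Y'$ arises from at most $N$ words $Y$. Summing over $Y$ completes the proof of \eqref{hardy}.

We now apply Davies' method \cite{Dav}. Let $P_t$ be the transition kernel of $Y^I$ killed at $\tau_I$, and write
\[
P_t(Y,Y')\big(\wt(Y)/\wt(Y')\big)^{1/2}=e^{t\mathsf{L}}(Y,Y'),
\]
where $\mathsf{L}$ is a symmetric matrix. For $0<\kappa\leq1$, the symmetric part of $e^{-\kappa\phi}\mathsf{L}e^{\kappa\phi}$ is obtained from $\mathsf{L}$ by multiplying the entry of each edge $e$ by $\cosh(\kappa\nabla_e\phi)$. Its quadratic form at the vector $f\sqrt{\wt}$ is therefore at most
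\[
-\D(f)+O(\kappa^2)\sum_{Y\text{ active}}\wt(Y)f(Y)^2 .
\]
Take $\kappa=c/K$ with $c$ small. By \eqref{hardy}, this is at most $O(Nq^d)\|f\|^2$. Since $TNq^d\to0$, the operator norm of $e^{-\kappa\phi}e^{t\mathsf{L}}e^{\kappa\phi}$ is $O(1)$ for $t\leq T$. Thus
\[
P_t(Y^I_0,Y)\,q^{-(E(Y)-E(Y^I_0))/2}=O\big(e^{-\kappa(d-1)}\big)\qquad\text{whenever }\phi(Y)\leq d+1 .
\]
Sum over the words $Y\in\cS_I$ that are one swap away from a contact at the right end, and integrate over $t\leq T$. The last swap has rate at most $1$ and changes the energy by $1$. The result is $O(T^2e^{-\kappa(d-1)})\leq e^{-c\delta/K}$.
\end{proof}

\subsection{Return to a ground state}

With $X$, $g$ and the markers as above, a \emph{period} lasts until the first time $\tau$ at which one of the following happens: a contact occurs, $V_g$ exceeds $2H$, the chain enters $\G$, or the time reaches $T$. Note that $\tau\leq\tau_I\wedge T$ for every arc $I$.

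\begin{lemma}\label{period}
For one period we have:
\begin{enumerate}[label=(\roman*)]
\item $\EE\big[q^{-(V(X_\tau)-V(X))};\ \text{contact at time }\tau\big]\leq e^{-c\delta/K}$;
\item $\PP(V_g(X_\tau)>2H)\leq q^{H/2}$;
\item $\PP(\tau=T)\leq e^{-N^2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), note that $V(X_\tau)-V(X)\leq V_g(X_\tau)-V_g(X)$. If the period ends by a contact in $I$, then $\tau=\tau_I$. By Lemma \ref{compare} and the independence of the arcs, the expectation is at most
\[
e^{O(N^{0.85})}\sum_I\EE\big[q^{-s_I\Delta_I(\tau_I)};\,\mathcal{C}_I\big]\prod_{I'\neq I}\EE M_{I'} .
\]
Since $2s_0\leq2s_I\leq1$, H\"older's inequality and Lemma \ref{contact} bound the first expectation in each term by $e^{-c\delta/K}$. By Lemma \ref{sup}, the product is at most $e^{O(N^{0.68})}$. As $\delta/K$ is of order $N^{0.89}$, (i) follows.

For (ii), the same two Lemmas \ref{compare} and \ref{sup} give $\EE\,q^{-(V_g(X_\tau)-V_g(X))}\leq e^{O(N^{0.85})}$. Apply Markov's inequality, using $V_g(X)\leq H$.

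For (iii), consider the product of the arc chains, which is reversible for the product of their weights. Let $\cS$ be the set of its states that are not in $\G$, have $V_g\leq2H$, and have no contact. We claim that each state of $\cS$ has a path of at most $N^2$ swaps that leaves $\cS$, along which the total energy never exceeds its initial value by more than $O(\sqrt H)$.

Suppose there is a misplaced letter in a middle arc, or a letter in a corner arc of the third type, such as a $C$ in the arc between $D_A$ and $D_B$. Move this letter to an end of its arc, in the direction in which its function $v$ decreases. It stays in the same interval of $g$, and passing a correctly placed letter lowers the energy. It passes $O(\sqrt H)$ misplaced letters, and it ends at a contact.

Otherwise the middle arcs are constant and each corner arc contains only two types. Swaps that lower the energy sort the corner arcs and lead to $\G$. This proves the claim.

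Apply Cauchy--Schwarz along these paths and sum over $\cS$, using Lemma \ref{few}. This gives $\gamma\|f\|^2\leq\D(f)$ for $f$ vanishing outside $\cS$, with $\gamma=\exp(-O(\sqrt H\log N))$. Any two weights differ by a factor $e^{O(N^2)}$, and $\gamma T\geq N^3$. So \eqref{exit} gives (iii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
Whenever a period ends by a contact at a state outside $\G$ with $V\leq H$, choose a new $g$ and new markers, and begin another period. Let $\mathcal{A}_n$ be the event that $n$ periods take place and all end by a contact. Let $V_n$ be the value of $V$ at the end of the $n$th period. By Lemma \ref{period}(i) and the strong Markov property,
\[
\EE\big[q^{-V_n};\,\mathcal{A}_n\big]\leq q^{-H/2}e^{-cn\delta/K}.
\]
It follows that $\PP(\mathcal{A}_n,\ V_n>H)\leq q^{H/2}$. Since $V\geq0$, it also follows that $\PP(\mathcal{A}_N)\leq q^{-H/2}e^{-cN\delta/K}\leq q^H$.

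If $\tau_\G>NT$, then either $\mathcal{A}_N$ occurs, or one of the first $N$ periods ends in one of three ways: by a contact with $V>H$, with $V_g>2H$, or at time $T$. The total probability is at most
\[
q^H+N\big(2q^{H/2}+e^{-N^2}\big)\leq q^{H/3}.\qedhere
\]
\end{proof}

\section{Stationary probabilities}\label{sec_stat}

\begin{proof}[Proof of Theorem \ref{main}]
Start from a uniformly random ground state. Let $\tau^+$ be the time of the first return to $\G$ after the first jump, and define
\[
\Xi(X)=\EE\int_0^{\tau^+}\mathbf{1}\{X_t=X\}\,dt .
\]
By rotation invariance, the uniform distribution on $\G$ is stationary for the successive returns to $\G$. Hence $\Xi$ is proportional to $\pi$. Its total mass is at least $1/(3q)$, the mean time until the first jump.

After the first jump we have $V\leq1$. So Proposition \ref{local} gives
\[
\PP(\tau^+>2NT)\leq e^{-3qNT}+q^{H/3}.
\]
Together with Proposition \ref{global}, and since $H=N^{1.01}$, this gives
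\begin{equation}\label{long}
\EE(\tau^+-2NT)_+\leq\PP(\tau^+>2NT)\,\max_X\EE_X\tau_\G\leq q^{H/4}.
\end{equation}

Couple the chain with three independent diagram chains started from $\emptyset$, so that the two agree until the time $\sigma$ at which a clearance vanishes. Lemma \ref{collision}, with $k=0$, gives
\[
\varepsilon:=\PP(\sigma<\tau^+)\leq\PP(\sigma\leq2NT)+\PP(\tau^+>2NT)=O(N^3Tq^m).
\]
By \eqref{long}, the part of $\Xi$ accumulated after time $\sigma$ has mass at most $2NT\varepsilon+q^{H/4}$.

Now consider the three diagram chains, run until their first return to $(\emptyset,\emptyset,\emptyset)$. Their expected occupation measure is exactly
\[
\frac{1}{3q}\,q^{|\lambda^1|+|\lambda^2|+|\lambda^3|}.
\]
At time $\sigma$ each diagram has at most $N^2$ boxes. The product chain has a positive spectral gap by Lemma \ref{diagram}(iii), and gives the empty triple positive stationary mass. So \eqref{exit} applies with a constant $\gamma>0$, and the expected further time to reach the empty triple is $O(N^2)$. Thus the part of this occupation measure accumulated after $\sigma$ has mass $O(N^2\varepsilon)$. The part accumulated before $\sigma$ is supported on triples with positive clearances, and its image in the state space is the part of $\Xi$ accumulated before $\sigma$.

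Consequently $\Xi$ differs from a multiple of $\nu_N$ by a signed measure of total variation $O(NT\varepsilon+q^{H/4})$. After normalizing,
\[
\|\pi-\nu_N\|_{\mathrm{TV}}=O(N^4T^2q^m)\leq q^me^{O(N^{3/5})}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Under $\nu_N$, the state is within $|\lambda^1|+|\lambda^2|+|\lambda^3|$ swaps of a ground state. There are $e^{O(\sqrt n)}$ triples of diagrams with $n$ boxes in total, which gives (i).

For (ii), the current of a species is the stationary mean of the total velocity of its letters, divided by $N$. This quotient is bounded by $1$, so by Theorem \ref{main} we may compute its mean under $\nu_N$. There, each swap that keeps all clearances positive is balanced by its reverse. By Lemma \ref{diagram}(i), the remaining swaps have total mean rate $O(Nq^m)$.
\end{proof}

\section{Concluding remarks}

Theorem \ref{main} shows that the description of the walls found in \cite{EKKMb} for equal densities holds at all positive densities. The failure of detailed balance affects the stationary state only at an exponentially small order.

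Several questions are not settled here. Corollary \ref{cor} gives only an upper bound on the currents. The heuristic of \cite{EKKMb} suggests that the current of the $A$'s is of order $|q^{N_B}-q^{N_C}|$, and it would be interesting to prove this and to find the constant. Our estimates are also not uniform as $q\to1$, so they do not reach the phase transition of \cite{CDE}. Finally, one can give the three kinds of swaps three different biases, in the spirit of the three rates of \cite{Man}. The block $BC$ of Example \ref{ex_pair} then no longer passes an $A$ at zero cost, and both Lemma \ref{contact} and the stages of Section \ref{sec_coarsen} would have to be modified.

\end{document}
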